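# The least primitive root and the least generating set on average

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g(p)$ be the least primitive root modulo $p$, and let $G(n)$ be the least $y$ such that the units up to $y$ generate $(\mathbb Z/n\mathbb Z)^\times$. Using the recently established zero-free half-plane for Dedekind zeta functions, we prove that all moments of $g(p)$ are bounded, and we find the exact exponential rate of its tail. We also prove the 1993 conjecture of Bach and Huelsbergen that $G(n)$ has average order $\log\log x\,\log\log\log x$. Under GRH we prove the 1997 conjecture of Elliott and Murata that $g(p)$ has a finite mean value. Both conjectures were open even under GRH.

## 1. Introduction

Throughout, $p,q,\ell$ denote primes. Let $g(p)$ be the least positive primitive root modulo $p$ and $g^*(p)$ the least prime one, so $g(p)\le g^*(p)$. Let $G(n)$ be the least positive integer $y$ such that the integers $a\le y$ coprime to $n$ generate $(\mathbb Z/n\mathbb Z)^\times$. GRH means the Riemann hypothesis for all Dedekind zeta functions.

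### 1.1 Previous results

**The least primitive root.** Burgess and Elliott [BE] proved that
$$\frac1{\pi(x)}\sum_{p\le x}g(p)\ll(\log x)^2(\log\log x)^4 .$$
Under GRH, Elliott and Murata [EM] improved this to $(\log x)(\log\log x)^{1+o(1)}$ and showed that the moments of order less than $1/2$ converge. They conjectured that $g(p)$ has a finite mean value, which computations put near $4.924$. Fan and Pollack [FP, §1] record that this is open even under GRH, and that the bound of [EM] is the best known.

**The least generating set.** Bach and Huelsbergen [BH] conjectured that
$$\frac1x\sum_{n\le x}G(n)\sim\log\log x\,\log\log\log x ,\tag{1.1}$$
and proved the lower bound. Burthe [Bu] bounded the average by $O((\log x)^{97})$. The best upper bounds are due to Bellotti [Be]: $O((\log x)^{8/3+\varepsilon})$ unconditionally, and $(4e^{-2}+o(1))(\log x)^2$ under GRH. She also proved that $G(n)\le(\log n)^2$ for almost all $n$. For prime moduli, Pollack [Po] showed under GRH that $G(p)$ has a finite mean.

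### 1.2 The analytic input

Apart from classical results, we use one statement.

> **(Z)** There is a constant $\theta<1$ such that, for every number field $K$, the function $\zeta_K(s)$ has no zeros in $\operatorname{Re}s>\theta$.

Building on work of OpenAI [O1, O2], this was proved by Cureton and Thorner with $\theta=31/32$ (see [Li, Introduction]) and by Liu [Li, Main theorem] with $\theta=0.8749$. These are recent preprints, and we use (Z) as a black box. Any $\theta<1$ suffices for us. In particular, all our results hold under GRH without those preprints.

### 1.3 New results

Let $\gamma$ be Euler's constant.

**Theorem 1.** *Given (Z), let $f$ be either $g$ or $g^*$. As $H\to\infty$, uniformly for $x\ge\exp(H^2)$,*
$$\#\{p\le x: f(p)>H\}=\pi(x)\exp\Bigl(-\bigl(e^{-\gamma}+o(1)\bigr)\frac{H}{(\log H)^2}\Bigr).$$

This rate is consistent with the maximal order $e^\gamma\log p\,(\log\log p)^2$ that Bach [Ba] conjectured for $g^*(p)$.

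We next define the conjectural moments. For $p\nmid a$ put $i_p(a)=(p-1)/\operatorname{ord}_p(a)$. We say that $a$ *fails the $q$-test* at $p$ if $q\mid i_p(a)$. Equivalently, $q\mid p-1$ and $a$ is a $q$th power modulo $p$. The primitive roots are the units that pass every test.

Let $S$ be a finite set of integers $\ge2$. By Chebotarev's theorem, the primes at which every $a\in S$ passes every test with $q\le\xi$ have a density. This density decreases to a limit $\alpha(S)$ as $\xi\to\infty$. These limits were evaluated by K. R. Matthews [KM]. For $n\ge0$ and $A>0$ put
$$\beta_g(n)=\sum_{S\subseteq\{2,\dots,n\}}(-1)^{|S|}\alpha(S),\qquad C_g(A)=\sum_{n\ge1}n^A\bigl(\beta_g(n-1)-\beta_g(n)\bigr).$$
Define $\beta_{g^*}$ and $C_{g^*}$ in the same way, with $S$ restricted to sets of primes.

**Theorem 2.** *Given (Z), let $f$ be either $g$ or $g^*$, and let $A>0$.*

*(a) The series $C_f(A)$ converges, and*
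$$\bigl(C_f(A)+o(1)\bigr)\pi(x)\le\sum_{p\le x}f(p)^A\ll_A\pi(x).$$

*(b) Suppose that Artin's conjecture holds, with the predicted density, for every integer base $a\ge2$. By Hooley [Ho], this is so under GRH. Then the primes with $f(p)=n$ have density $\beta_f(n-1)-\beta_f(n)$, and*
$$\sum_{p\le x}f(p)^A\sim C_f(A)\,\pi(x).$$

*(c) Conversely, this asymptotic formula implies Artin's conjecture, with the predicted density, for the base $2$.*

**Theorem 3.** *Given (Z), for every fixed $A>0$,*
$$\frac1x\sum_{n\le x}G(n)^A\sim(\log\log x\,\log\log\log x)^A .$$
*In particular, (1.1) is true. Moreover, all but $o(x)$ integers $n\le x$ satisfy*
$$\omega(n)-1\le\pi(G(n))\le\omega(n)+7\log\log\log x .\tag{1.2}$$

By (1.2) and the Erdős–Kac theorem, $\pi(G(n))$ is asymptotically Gaussian with mean and variance $\log\log x$.

In view of §1.2, Theorems 1, 2(a) and 3 are unconditional. Theorem 2(b), which contains the Elliott–Murata conjecture, remains conditional. Part (c) shows that it cannot be made unconditional without proving Artin's density conjecture for the base $2$.

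### 1.4 Method

Goldmakher, Martin and Péringuey [GMP] refine Hooley's sieve by replacing the indicator of "no test is failed" with $z^{\text{number of failed tests}}$. They expand this weight by Möbius inversion and average it using degrees of Kummer fields. They also truncate the set of tests to obtain one-sided bounds for expectations.

We apply this deformation to many bases at once, with $z$ marking the number of *bases* that pass all the small tests. The generating function shows that many bases survive, except on a very thin set of primes. For a single base, (Z) does not control the tests with $q$ larger than a small power of $x$. For many bases this does not matter, because such tests can usually eliminate only boundedly many of them.

For $G(n)$ we adjoin the prime factors of $n$ one at a time. When generation first breaks down, at a prime $p$, a large space of bases must fail a common test at $p$. The same estimates show that this is rare.

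## 2. Preliminaries

We may assume $\theta\ge1/2$. Fix
$$\delta=(1-\theta)/5,\qquad B=\lceil4/\delta\rceil .$$
Implied constants may depend on $\theta$. The first lemma is standard (compare [FSW]), but we include a proof to make the uniformity clear.

**Lemma 4.** *Let $x\ge2$.*

*(a) Let $K/\mathbb Q$ be Galois of degree $N$, and let $R$ be the product of the ramified primes. The number of $p\le x$ that split completely in $K$ is*
$$\operatorname{Li}(x)/N+O\bigl(x^{1-\delta}\log(2NR)\bigr).$$

*(b) If $\chi$ is a nonprincipal character modulo $m$, then $\sum_{\ell\le x}\chi(\ell)\log\ell\ll x^{1-\delta}\log m$.*

*Proof.* (a) Put $\mathcal L=\log(2NR)$. By [Se, Proposition 6], the discriminant satisfies $\log|\Delta_K|\le N\mathcal L$. By [LO, Lemmas 5.4 and 5.6], for $1/2\le\operatorname{Re}s\le2$ and $t=\operatorname{Im}s$,
$$\frac{\zeta_K'}{\zeta_K}(s)+\frac1{s-1}=\sum_{|\operatorname{Im}\rho-t|\le1}\frac1{s-\rho}+O\bigl(N\mathcal L\log(|t|+2)\bigr).$$
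The sum is over nontrivial zeros and has $O(N\mathcal L\log(|t|+2))$ terms. Put $\sigma=(1+\theta)/2$. By (Z), each term is $O(1)$ when $\operatorname{Re}s\ge\sigma$.

Let $\psi_K$ be the Chebyshev function of $K$. Moving the contour to $\operatorname{Re}s=\sigma$ gives, for all $y>0$,
$$\int_0^y\psi_K(u)\,du=\frac{-1}{2\pi i}\int_{(2)}\frac{\zeta_K'}{\zeta_K}(s)\frac{y^{s+1}}{s(s+1)}\,ds=\frac{y^2}2+O(N\mathcal Ly^{1+\sigma}).$$
Take differences over $[x-h,x]$ and $[x,x+h]$, where $h=x^{(1+\sigma)/2}=x^{1-(1-\theta)/4}$. Since $\psi_K$ is nondecreasing, we get $\psi_K(x)=x+O(N\mathcal Lh)$.

Proper prime powers and ramified primes contribute $O(N\sqrt x+N\log R)$ to $\psi_K(x)$. An unramified prime $p$ contributes $N\log p$ if it splits completely, and nothing otherwise. Divide by $N$ and sum by parts.

(b) Apply the same argument to the primitive character $\chi'$ inducing $\chi$. It gives $\int_0^y\psi(u,\chi')\,du\ll y^{1+\sigma}\log m$. On $[x,x+h]$ the function $\psi(u,\chi')$ varies by $O(h\log x)$, so $\psi(x,\chi')\ll h\log(mx)$. Removing prime powers and the primes dividing $m$ costs $O(\sqrt x+\log m)$. ∎

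We use part (a) in the following form. Let $H\ge2$ and $r\le H$. Let $a_1,\dots,a_r$ be positive integers with no prime factor above $H$, and let $d_1,\dots,d_r$ divide $m$. Put
$$K=\mathbb Q(\zeta_m,a_1^{1/d_1},\dots,a_r^{1/d_r}).$$
This Galois field has degree at most $m^{H+1}$, and $\log R\le\log m+O(H)$. A prime $p>H$ splits completely in $K$ exactly when $m\mid p-1$ and each $a_\nu$ is a $d_\nu$th power modulo $p$. Hence
$$\#\{H<p\le x:\ m\mid p-1,\ \ d_\nu\mid i_p(a_\nu)\ \text{for all }\nu\}=\frac{\operatorname{Li}(x)}{[K:\mathbb Q]}+O(x^{1-\delta}H\log2m).\tag{2.1}$$

**Lemma 5.** *(a) Let $L$ be a finite set of primes unramified in a number field $F$. Let $d_\ell$, for $\ell\in L$, be positive integers with no prime factor in $L$. Then $[F(\ell^{1/d_\ell}:\ell\in L):F]=\prod_{\ell\in L} d_\ell$.*

*(b) Let $q\mid m$, where either $q$ is odd or $m=2$. If $a_1,\dots,a_j$ are independent in $\mathbb Q^\times/(\mathbb Q^\times)^q$, then their $q$th roots generate an extension of $\mathbb Q(\zeta_m)$ of degree $q^j$.*

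*Proof.* (a) Adjoin the radicals one at a time. When we reach $\ell$, it is still unramified, so $X^{d_\ell}-\ell$ is Eisenstein at any prime above $\ell$.

(b) By Kummer theory, it suffices to show that a rational $a$ that is not a $q$th power in $\mathbb Q$ is not one in $\mathbb Q(\zeta_m)$. This is trivial for $m=2$. For odd $q$, a root of the irreducible polynomial $X^q-a$ lying in $\mathbb Q(\zeta_m)$ would generate a normal field of degree $q$. That field would contain $\zeta_q$, which is impossible because $q-1\nmid q$. ∎

The next argument is due to C. R. Matthews [CM]; see also [GM].

**Lemma 6.** *Let $\ell_1,\dots,\ell_B\le H$ be distinct primes. The number of $p\in(H,x]$ at which they all fail a common test $q>x^{\delta/2}$ is $O(x^{1-\delta/4}\log H)$.*

*Proof.* Modulo such a $p$, they generate a group of order at most $U=x^{1-\delta/2}$. Put $E=\lfloor U^{1/B}\rfloor$, so that $(E+1)^B>U$. By the pigeonhole principle, $p$ divides the numerator of $\ell_1^{e_1}\cdots\ell_B^{e_B}-1$ for some nonzero integer vector with all $|e_\nu|\le E$.

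There are $O(U)$ such vectors. Each numerator is nonzero and has $O(E\log H)$ prime factors. Finally, $UE\le x^{(1-\delta/2)(1+\delta/4)}\le x^{1-\delta/4}$. ∎

**Lemma 7.** *We have $G(m)\ll(\log2m)^{1/\delta}$ and $g^*(p)\ll(2^{\omega(p-1)}\log p)^{1/\delta}$.*

*Proof.* Suppose $2\le y<G(m)$. Some nonprincipal character modulo $m$ equals $1$ at every prime $\ell\le y$ not dividing $m$. Lemma 4(b) and Chebyshev's estimate give $y\ll y^{1-\delta}\log m$.

The indicator function of the primitive roots modulo $p$ is
$$\frac{\varphi(p-1)}{p-1}\sum_{d\mid p-1}\frac{\mu(d)}{\varphi(d)}\sum_{\operatorname{ord}\chi=d}\chi .$$
If $2\le y<g^*(p)$, its sum over $\ell\le y$ with weight $\log\ell$ vanishes. Separating the term $d=1$ and using Lemma 4(b) gives $y\ll2^{\omega(p-1)}y^{1-\delta}\log p$. ∎

## 3. Proof of Theorem 1

Let $H$ be large, let $x\ge\exp(H^2)$, and put $T=H/(\log H)^2$. In this section, $o(1)$ refers to $H\to\infty$ and is uniform in $x$.

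Call a quantity *negligible* if it is $O(\pi(x)e^{-2T})$. For fixed $\eta>0$, the quantity $x^{1-\eta}$ is negligible, and so is the number of primes $p\le H$. Note also that $\exp(o(H^2))=x^{o(1)}$.

Since $g\le g^*$, it suffices to prove the upper bound for $g^*$ and the lower bound for $g$.

### 3.1 The generating function

Put
$$w=\frac H{\sqrt{\log H}},\qquad W=\prod_{q\le w}q,\qquad L=\{\ell:w<\ell\le H\},\qquad k=|L|.$$
The prime number theorem and Mertens's theorem give
$$k\sim H/\log H,\qquad k\,\varphi(W)/W\sim e^{-\gamma}T.\tag{3.1}$$
For $p>H$, let $X(p)$ be the number of $\ell\in L$ that pass all tests $q\le w$ at $p$.

Let $M$ be a random divisor of $W$ that contains each prime $q\le w$ independently with probability $1/(q-1)$. Thus $\mathbb P(m\mid M)=1/\varphi(m)$ for every $m\mid W$.

**Proposition 8.** *Uniformly for $0\le z\le1$,*
$$\sum_{H<p\le x}z^{X(p)}=\operatorname{Li}(x)\,\mathbb E\Bigl[\Bigl(1-(1-z)\frac{\varphi(M)}M\Bigr)^k\Bigr]+O(x^{1-\delta/2}).$$

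*Proof.* Set $c_z(1)=z$, and $c_z(d)=-(1-z)\mu(d)$ for $d>1$. Then $|c_z(d)|\le1$, and for every $n\ge1$,
$$\sum_{d\mid n}c_z(d)=\begin{cases}z,&n=1,\\1,&n>1,\end{cases}\qquad\quad\sum_{d\mid n}\frac{c_z(d)}d=1-(1-z)\frac{\varphi(n)}n.\tag{3.2}$$
By the first identity,
$$z^{X(p)}=\prod_{\ell\in L}\ \sum_{d\mid(W,\,i_p(\ell))}c_z(d).$$

Expand the product as a sum over tuples $(d_\ell)_{\ell\in L}$ of divisors of $W$. For each tuple apply (2.1) with $m=\operatorname{lcm}(d_\ell)$. By Lemma 5(a) with $F=\mathbb Q(\zeta_m)$, the degree is $\varphi(m)\prod d_\ell$. There are $2^{k\pi(w)}=\exp(o(H^2))$ tuples, and $\log 2m\ll H$, so the total error is $O(x^{1-\delta/2})$.

The coefficient of $\operatorname{Li}(x)$ is
$$\sum_{(d_\ell)}\mathbb P(d_\ell\mid M\text{ for all }\ell)\prod_{\ell\in L}\frac{c_z(d_\ell)}{d_\ell}=\mathbb E\Bigl[\Bigl(\sum_{d\mid M}\frac{c_z(d)}d\Bigr)^k\Bigr].$$
The second identity in (3.2) completes the proof. ∎

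### 3.2 The remaining tests eliminate few bases

Put $j=\lceil6T/\log\log H\rceil$.

**Proposition 9.** *For all but a negligible number of $p\in(H,x]$, at most $2j$ elements of $L$ fail a test with $q>w$.*

*Proof.* We split the tests into three ranges.

**Range $w<q\le e^H$.** Suppose at least $j$ elements of $L$ fail a test in this range. Then there are a set $J\subseteq L$ of size $j$ and primes $q_\ell\in(w,e^H]$ such that $q_\ell\mid i_p(\ell)$ for all $\ell\in J$.

Let $m$ be the product of the distinct $q_\ell$. Apply Lemma 5(b) to each $q\mid m$. The resulting extensions of $\mathbb Q(\zeta_m)$ have coprime degrees, so the degree in (2.1) is $\varphi(m)\prod_{\ell\in J}q_\ell$. There are at most $(ke^H)^j=\exp(o(H^2))$ choices of $J$ and $(q_\ell)$, and $\log m\le jH$. The errors in (2.1) therefore have a negligible sum.

To sum $1/(\varphi(m)\prod q_\ell)$ for a fixed $J$, choose the $q_\ell$ in turn. A prime $q$ that has already been used contributes a factor $1/q$, and a new one contributes $1/(q(q-1))$. At each step the possible factors sum to at most
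$$\frac{j-1}w+\sum_{q>w}\frac1{q(q-1)}\le\frac{2j}w .$$
Since $k/w\sim(\log H)^{-1/2}$, the main terms total at most
$$\operatorname{Li}(x)\binom kj\Bigl(\frac{2j}w\Bigr)^j\le\operatorname{Li}(x)\Bigl(\frac{2ek}w\Bigr)^j=\pi(x)e^{-(3+o(1))T}.$$
This is negligible.

**Range $e^H<q\le x^{\delta/2}$.** By (2.1) and Lemma 5(b), the number of $p$ at which some $\ell\in L$ fails such a test is
$$\ll k\sum_{e^H<q\le x^{\delta/2}}\Bigl(\frac{\pi(x)}{q^2}+x^{1-\delta}H\log q\Bigr)\ll He^{-H}\pi(x)+H^2x^{1-\delta/2}.$$
This is negligible.

**Range $q>x^{\delta/2}$.** Fewer than $2/\delta$ such primes divide $p-1$. So if at least $2B/\delta$ elements of $L$ fail tests in this range, then $B$ of them fail a common test. By Lemma 6, this happens for $O(H^Bx^{1-\delta/4}\log H)$ primes, which is negligible.

At every other prime, fewer than $j+2B/\delta\le2j$ elements fail. ∎

### 3.3 The upper bound

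If $g^*(p)>H$, then every base counted by $X(p)$ fails a test with $q>w$. By Proposition 9, $X(p)\le2j$ for all but a negligible number of these primes.

Take $z=1/\log\log H$, so that $z^{-2j}=e^{o(T)}$. We always have $\varphi(M)/M\ge\varphi(W)/W$. Proposition 8 and (3.1) therefore give
$$\#\{H<p\le x:X(p)\le2j\}\le z^{-2j}\sum_{H<p\le x}z^{X(p)}\le\pi(x)e^{-(e^{-\gamma}+o(1))T}.$$
This is the required upper bound.

### 3.4 The lower bound

We must now exclude composite primitive roots as well. Put
$$u=(\log H)^2,\qquad v=H/u,\qquad W_0=\prod_{q\le H/(\log H)^5}q,\qquad L_0=\{\ell:v<\ell\le H\}.$$
Let $F$ be the field generated by $\zeta_{W_0}$, the numbers $\ell^{1/W_0}$ for $\ell\le u$, and the numbers $\sqrt\ell$ for $u<\ell\le v$. It is unramified at the primes of $L_0$, and
$$\log[F:\mathbb Q]\le(1+u)\log W_0+\pi(v)\log2\ll H/(\log H)^3=o(T).$$
Let $\mathcal P$ be the set of $p\in(H,x]$ that split completely in $F$ and satisfy $(i_p(\ell),W_0)>1$ for every $\ell\in L_0$.

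We claim that $g(p)>H$ for all $p\in\mathcal P$. Let $1\le a\le H$. If $a$ has no prime factor above $v$, then $a$ is a square modulo $p$, since $W_0$ is even. Otherwise $a=b\ell$ with $\ell\in L_0$ and $b<u$. Then $\ell$ is a $q$th power modulo $p$ for some $q\mid W_0$, and $b$ is a $W_0$th power. So $a$ fails the $q$-test, and the claim follows.

We count $\mathcal P$ by the expansion used in Proposition 8, now with $z=0$, applying (2.1) with $m=W_0$. By Lemma 5(a), the tuple $(d_\ell)_{\ell\in L_0}$ gives a field of degree $[F:\mathbb Q]\prod d_\ell$. There are again $\exp(o(H^2))$ tuples. Hence (3.2) yields
$$|\mathcal P|=\frac{\operatorname{Li}(x)}{[F:\mathbb Q]}\Bigl(1-\frac{\varphi(W_0)}{W_0}\Bigr)^{|L_0|}+O(x^{1-\delta/2}).$$
Here $|L_0|\sim H/\log H$ and $\varphi(W_0)/W_0\sim e^{-\gamma}/\log H$. Thus $|\mathcal P|=\pi(x)e^{-(e^{-\gamma}+o(1))T}$, and Theorem 1 is proved. ∎

## 4. Proof of Theorem 2

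Write $P_x(\cdot)$ for the proportion of primes $p\le x$ with a given property. Put $N=\lfloor\sqrt{\log x}\rfloor$. Theorem 1 implies
$$P_x(f>n)\ll e^{-\sqrt n}\qquad(0\le n\le N).\tag{4.1}$$
For fixed $C\ge1$ we have $\sum_{n\le x}C^{\omega(n)}\ll_C x(\log x)^{C-1}$. So Lemma 7 gives $\sum_{p\le x}f(p)^{2A}\ll_A\pi(x)(\log x)^{O_A(1)}$. By Cauchy–Schwarz and (4.1),
$$\sum_{p\le x,\ f(p)>N}f(p)^A\ll_A\pi(x)(\log x)^{O_A(1)}e^{-\sqrt N/2}=o(\pi(x)).$$
We may therefore replace $f$ by $\min(f,N)$. With $\lambda_n=(n+1)^A-n^A$, this gives
$$\frac1{\pi(x)}\sum_{p\le x}f(p)^A=\sum_{0\le n<N}\lambda_nP_x(f>n)+o(1).\tag{4.2}$$

**(a)** The upper bound follows from (4.1) and (4.2).

For the lower bound we truncate the tests, as in [GMP, §8]. Let $E(n,\xi)$ be the set of odd primes $p>n$ at which every $a\in\{2,\dots,n\}$ fails some test $q\le\xi$. When $f=g^*$, impose this only for prime $a$. By inclusion–exclusion, $E(n,\xi)$ has a density, and this density tends to $\beta_f(n)$ as $\xi\to\infty$. Since $f>n$ on $E(n,\xi)$,
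$$\liminf_{x\to\infty}P_x(f>n)\ge\beta_f(n).\tag{4.3}$$
In particular, $0\le\beta_f(n)\ll e^{-\sqrt n}$. So $C_f(A)$ converges, and by partial summation it equals $\sum_{n\ge0}\lambda_n\beta_f(n)$. Fatou's lemma applied to (4.2) gives the lower bound.

**(b)** Artin's conjecture for $a$ says that the primes having $a$ as a primitive root have density $\alpha(\{a\})$. For squares this is trivially true, with density $0$. It follows that the primes at which $a$ passes all tests $q\le\xi$, but is not a primitive root, have a density that tends to $0$ as $\xi\to\infty$.

Let $p>n$ be odd, with $f(p)>n$ and $p\notin E(n,\xi)$. Then $p$ lies in one of these sets for some $2\le a\le n$. Hence $P_x(f>n)\to\beta_f(n)$ for each $n$. By (4.1), dominated convergence applies to (4.2), and (b) follows.

**(c)** Suppose that (4.2) tends to $\sum_n\lambda_n\beta_f(n)$. Apply (4.3) and Fatou's lemma to the terms with $n\ne2$. This forces $\limsup P_x(f>2)\le\beta_f(2)$. Together with (4.3), it gives
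$$P_x(f>2)\to\beta_f(2)=1-\alpha(\{2\}).$$
This is Artin's conjecture for the base $2$. ∎

## 5. Proof of Theorem 3

Let $\omega_H(n)$ be the number of primes $\ell\le H$ dividing $n$. The next proposition says that the available primes up to $H$ almost always generate the group once they slightly outnumber the prime factors of $n$.

**Proposition 10.** *Let $x\ge16$, let $H$ be sufficiently large in terms of $\theta$, and let $j\ge B$ be an integer. The number of $n\le x$ with*
$$G(n)>H\qquad\text{and}\qquad\omega(n)+\omega_H(n)\le\pi(H)-j\tag{5.1}$$
*is $\ll x\bigl(2^{-j}\log\log x+\exp(-H^{\delta/5})\bigr)$, uniformly in $x$, $H$ and $j$.*

*Proof.* Write $\Gamma_m=(\mathbb Z/m\mathbb Z)^\times$ and $L(m)=\{\ell\le H:\ell\nmid m\}$. Then $G(m)\le H$ if and only if $L(m)$ generates $\Gamma_m$.

Call $m$ *admissible* if $L(m)$ generates $\Gamma_m$ and $|L(m)|\ge\omega(m)+1+j$. Call a prime $p>H$ with $p\nmid m$ *bad for $m$* if $L(m)$ does not generate $\Gamma_{mp}$.

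**Step 1: locating the first failure.** Put $P=\exp(H^{\delta/4})$, which exceeds $H$, and $Z=\exp(H^{\delta/2})$. Let $n_0$ be the largest divisor of $n$ with no prime factor above $P$. By Rankin's method with $\eta=1/\log P$, the number of $n\le x$ with $n_0>Z$ is at most
$$xZ^{-\eta}\prod_{p\le P}(1-p^{\eta-1})^{-1}\ll x\exp(-H^{\delta/4})(\log P)^{O(1)}.$$
The number of $n\le x$ divisible by the square of a prime above $P$ is $O(x/P)$. Both bounds are acceptable, so we discard these $n$.

For a remaining $n$ satisfying (5.1), Lemma 7 gives $G(n_0)\ll H^{1/2}$, and hence $G(n_0)\le H$. Multiply $n_0$ by the other prime factors of $n$ in increasing order. The set $L(\cdot)$ does not change, since $P>H$. It generates the unit group at the start but not at the end. So we can write $n=mpm'$, where:

- $p>P$, all prime factors of $m$ are less than $p$, and all those of $m'$ exceed $p$;
- $L(m)=L(n)$ generates $\Gamma_m$, and $p$ is bad for $m$.

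The integer $m$ is admissible, because (5.1) gives
$$|L(m)|=\pi(H)-\omega_H(n)\ge\omega(n)+j\ge\omega(m)+1+j.$$

**Step 2: bad primes are rare.** Let $t\ge P$, and let $m$ be admissible with no prime factor above $t$. We claim that, uniformly in $m$,
$$\#\{p\le t:p\text{ is bad for }m\}\ll2^{-j}\frac t{\log t}+Ht^{1-\delta/4}.\tag{5.2}$$

Let $\Lambda$ be the subgroup of $\mathbb Q^\times$ generated by $L(m)$. For each prime $q$ define the $\mathbb F_q$-vector space
$$V_q=\ker\bigl(\Lambda/\Lambda^q\to\Gamma_m/\Gamma_m^q\bigr).$$
The group $\Gamma_m$ is a product of at most $\omega(m)+1$ cyclic groups, so $\dim V_q\ge j$. If $q\nmid\varphi(m)$, then $V_q=\Lambda/\Lambda^q$. These spaces do not depend on $p$.

Suppose $p$ is bad. Then some character of $\Gamma_{mp}=\Gamma_m\times\Gamma_p$, of prime order $q$, is trivial on $\Lambda$. Write it as $\psi\chi$, with $\psi$ modulo $m$ and $\chi$ modulo $p$. The character $\chi$ is nontrivial, because $\Lambda$ maps onto $\Gamma_m$. So $\chi$ has order $q$, and $q\mid p-1$.

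If $a$ represents an element of $V_q$, then $\psi(a)=1$, and therefore $\chi(a)=1$. Thus *every element of $V_q$ fails the $q$-test at $p$*. We distinguish three cases.

*(i) $q\le t^{\delta/2}$.* For each such $q$, choose positive integers in $\Lambda$ representing $j$ independent elements of $V_q$. Note that $j\le H$. By (2.1) with modulus $q$, and Lemma 5(b), the number of $p$ in this case is at most
$$\sum_{q\le t^{\delta/2}}\Bigl(\frac{\operatorname{Li}(t)}{(q-1)q^j}+O(t^{1-\delta}H\log q)\Bigr)\ll2^{-j}\frac t{\log t}+Ht^{1-\delta/2}.$$

*(ii) $q>t^{\delta/2}$ and $q\mid\varphi(m)$.* Such a $q$ divides $\prod_{\ell\mid m}\ell(\ell-1)$, which is at most $t^{2H}$ because $\omega(m)\le H$. So there are at most $4H/\delta$ such $q$. Each accounts for at most $t/q$ primes $p\equiv1\pmod q$. The total is $O(Ht^{1-\delta/2})$.

*(iii) $q>t^{\delta/2}$ and $q\nmid\varphi(m)$.* The $B$ smallest elements of $L(m)$ all fail the $q$-test at $p$. By Lemma 6, there are $O(t^{1-\delta/4}\log H)$ such $p$.

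This proves (5.2).

**Step 3: summation.** Let $t=2^iP$ with $i\ge1$ and $t<2x$. Consider the integers $n=mpm'$ from Step 1 with $t/2<p\le t$. Then $n'=mm'\le2x/t$.

The integer $m$ is the part of $n'$ composed of primes below $p$. So a given $n'$ allows at most $1+\nu(n')$ values of $m$, where $\nu(n')$ counts the primes in $(t/2,t]$ dividing $n'$. The number of pairs $(m,m')$ is therefore at most
$$\sum_{n'\le2x/t}\bigl(1+\nu(n')\bigr)\le\frac{2x}t\Bigl(1+\sum_{t/2<\ell\le t}\frac1\ell\Bigr)\ll\frac xt .$$
For each pair, (5.2) bounds the number of $p$. Summing over $t$ gives
$$\ll x\sum_t\Bigl(\frac{2^{-j}}{\log t}+Ht^{-\delta/4}\Bigr)\ll x\bigl(2^{-j}\log\log x+HP^{-\delta/4}\bigr).$$
Since $HP^{-\delta/4}\ll\exp(-H^{\delta/5})$, the proposition follows. ∎

We now deduce Theorem 3. Let $x$ be large, put $Y=\log\log x$, and let $p_k$ denote the $k$th prime. Put $\kappa(n)=\pi(G(n))$. For $n\ge3$ the number $G(n)$ is prime, so $G(n)=p_{\kappa(n)}$.

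**Lower bound** (as in [BH]). For $n\ge3$, the group $\Gamma_n$ maps onto $(\mathbb Z/2\mathbb Z)^{\omega(n)-1}$. Hence
$$\kappa(n)\ge\omega(n)-1.\tag{5.3}$$
By the Hardy–Ramanujan theorem, $\omega(n)\sim Y$ for almost all $n\le x$. Since $p_k\sim k\log k$, we obtain $\sum_{n\le x}G(n)^A\ge(1+o(1))\,x\,(Y\log Y)^A$.

**Upper bound.** Fix $0<\varepsilon<1$. We claim that, uniformly for all integers $k\ge(1+\varepsilon)Y$,
$$\#\{n\le x:\kappa(n)>k\}\ll_\varepsilon x\exp(-k^{\delta/5}).\tag{5.4}$$

Take $H=p_k$ and $j=\lfloor\varepsilon k/4\rfloor$. Since $Y\le k\le H$, Proposition 10 gives this bound for the integers with $\omega(n)+\omega_H(n)\le k-j$.

For the other integers, put $z=1+\varepsilon/2$ and write
$$z^{\omega(n)+\omega_H(n)}=\sum_{d\mid n}b(d).$$
The function $b$ is nonnegative, multiplicative and supported on squarefree integers. It satisfies $b(p)=z^2-1$ for $p\le H$ and $b(p)=z-1$ for $p>H$. Since $z^2-z<1$,
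$$\sum_{n\le x}z^{\omega(n)+\omega_H(n)}\le x\prod_{p\le x}\Bigl(1+\frac{b(p)}p\Bigr)\ll xe^{\varepsilon Y/2}\log H.$$
Now $\log z\ge\frac\varepsilon2(1-\frac\varepsilon4)$ and $k-j\ge(1-\frac\varepsilon4)k$. So the number of $n\le x$ with $\omega(n)+\omega_H(n)>k-j$ is
$$\ll x(\log H)\exp\Bigl(-\frac{\varepsilon k}2\Bigl[\Bigl(1-\frac\varepsilon4\Bigr)^2-\frac1{1+\varepsilon}\Bigr]\Bigr).$$
The bracket is positive, because $(1-\varepsilon/4)^2>1-\varepsilon/2>1/(1+\varepsilon)$. This proves (5.4).

With $k_0=\lceil(1+\varepsilon)Y\rceil$, it follows that
$$\frac1x\sum_{n\le x}G(n)^A\le p_{k_0}^A+O_\varepsilon\Bigl(\sum_{k\ge k_0}p_{k+1}^A\exp(-k^{\delta/5})\Bigr)=\bigl((1+\varepsilon+o(1))\,Y\log Y\bigr)^A.$$
Letting $\varepsilon\to0$ proves the asymptotic formula.

**Proof of (1.2).** The left inequality is (5.3). For the right one, apply Proposition 10 with $j=\lceil5\log Y\rceil$ and $H=p_k$, for every integer $k\in[Y/2,2Y]$. The number of $n\le x$ satisfying (5.1) for at least one such $k$ is
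$$\ll xY\bigl(Y^{1-5\log2}+\exp(-(Y/2)^{\delta/5})\bigr)=o(x).$$

By (5.3), the Hardy–Ramanujan theorem and (5.4), almost all $n\le x$ have $k=\kappa(n)-1\in[Y/2,2Y]$. For this $k$ we have $G(n)>p_k$. Hence almost all $n\le x$ satisfy
$$\kappa(n)-1-j<\omega(n)+\omega_{p_k}(n)\le\omega(n)+\omega_{Y^2}(n).$$
The mean of $\omega_{Y^2}(n)$ over $n\le x$ is $O(\log\log Y)$, so $\omega_{Y^2}(n)\le\log Y$ for almost all $n\le x$. Thus $\kappa(n)\le\omega(n)+7\log Y$ for almost all $n\le x$. ∎
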